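\documentclass[letterpaper, 10pt]{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{vojta}{Vojta's inequality}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Nm}{\operatorname{N}}
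\newcommand{\hst}{h_{\mathrm{st}}}
\newcommand{\Dc}{D^{\mathrm{cub}}}
\newcommand{\lm}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{Counting abelian varieties of bounded Faltings height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We count the abelian varieties of any given dimension, over any number field, whose Faltings height is bounded, and obtain an asymptotic formula with a power-saving error. Almost all of them are products of elliptic curves, and almost all of the simple ones are Weil restrictions of elliptic curves. The proof assumes Vojta's truncated height inequality for rational points over $\Q$, a proof of which has recently been announced by OpenAI. We use it to turn the problem into one about lattices of tangent vectors, which we control by a positivity theorem for subvarieties of the moduli space.
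\end{abstract}

\section{Introduction}

Fix a number field $K$ and an integer $g\ge1$. For an abelian variety $A$ over $K$, let $h(A)$ be its Faltings height and put $H(A)=e^{h(A)}$. By theorems of Faltings \cite{Fal} and Zarhin \cite{Zar}, the number
\[ N_g(X)=\#\{A/K \mid \dim A=g,\ H(A)\le X\} \]
of isomorphism classes of bounded height is finite. This makes the Faltings height a natural way to order abelian varieties, and it needs no equations or polarization. To say anything about a typical abelian variety in this ordering, one first has to know how $N_g(X)$ grows.

For elliptic curves over $\Q$ the answer is due to Hortsch \cite{Hor}, who proved that
\[ N_1(X)=\kappa_\Q X^{10}+O(X^6(\log X)^3) \]
for an explicit $\kappa_\Q>0$, by counting Weierstrass equations as lattice points. Elliptic curves have recently been counted in the other two natural orderings as well. Chan and Koymans \cite{CK} count them by discriminant, assuming the $abc$ conjecture. Jeong, Oh and Park \cite{JOP} count them by conductor, assuming Vojta's truncated height inequality \cite{Voj98}, a proof of which has been announced by OpenAI \cite{OAI}.

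For $g\ge2$ we know of no asymptotic formula in the literature. Han and Park \cite{HP} give upper bounds for certain abelian surfaces over $\mathbb F_q(t)$, and the Batyrev--Manin conjectures for stacks \cite{DY,ESZB} provide a general framework. But abelian varieties of large dimension cannot be written down with free parameters. Their moduli spaces are of general type, there are infinitely many of them (one for each type of polarization), and the rational points might gather on subvarieties that nobody can list.

In this paper we show that Vojta's inequality settles the problem for all $g$ and $K$. We obtain
\[ N_g(X)\sim \frac{10^{g-1}\kappa_K^{\,g}}{g!\,(g-1)!}\,X^{10}(\log X)^{g-1}, \]
where $\kappa_K$ is the constant for elliptic curves over $K$, together with lower order terms and a power-saving error. The main term is the number of products of $g$ elliptic curves. So the exponent $10$ does not grow with the dimension, and $100\%$ of abelian varieties are such products.

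Some strong input is to be expected here. Taking Weil restrictions of a fixed elliptic curve, our formula implies that there are $O(U^{5+\epsilon})$ number fields of degree $g$ and discriminant at most $U$. The best unconditional exponent we know of is of order $(\log g)^2$ \cite{LOT}.

Several ideas in the proof come from elsewhere. Applying a Diophantine statement to high powers of a variety goes back to Caporaso, Harris and Mazur \cite{CHM}, and is how \cite{JOP} proceeds for $\PP^1$. The lattices in Section~\ref{lattices} are in the spirit of Pasten's arithmetic derivatives \cite{Pas}, and we view heights along an ultrafilter as a movable curve class, as in the theory of globally valued fields \cite{GVF}. Vojta's inequality has also been used to produce logarithmic derivatives in \cite{Bou} and to study Manin's conjecture in \cite{Man}.

\section{Faltings height}\label{height}

Let $A$ be an abelian variety of dimension $g$ over a number field $K$. We define $h(A)$ to be the Arakelov degree of the line bundle of invariant $g$-forms on the N\'eron model, with the metric $\|\omega\|_v^2=2^{-g}\int_{A(\overline{K_v})}|\omega\wedge\overline\omega|$. We do not divide by $[K:\Q]$ or enlarge $K$, so the height $H_F$ of \cite{Hor} is $H^{12}$. The usual stable height is written $\hst$.

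Our one hypothesis is the following case of \cite[Conjecture 2.3]{Voj98}. Here and below, snc means simple normal crossings.

\begin{vojta}
Let $Y$ be a smooth projective variety over $\Q$, $D$ an snc divisor, $h$ an ample height and $\epsilon>0$. Fix a model of $(Y,D)$ over $\Z$. There is a proper closed subset $Z\supseteq D$ such that all $y\in(Y\setminus Z)(\Q)$ satisfy
\[ h_{K_Y+D}(y)\le \sum_{p\,:\,(y \bmod p)\in D}\log p+\epsilon h(y)+O(1). \]
\end{vojta}

This is contained in the announced result \cite[Theorem A]{OAI}, which is quoted as Theorem 2.2 of \cite{JOP}. We have not checked that proof, so we carry the inequality as an assumption. It is not used in Sections \ref{cost} and \ref{subvar} or in Lemma~\ref{elliptic}.

Let $\cR$ be the set of abelian varieties over $K$ isomorphic to a Weil restriction $\Res_{L/K}E$, where $L/K$ is finite and $E/L$ is an elliptic curve without complex multiplication whose $[L:K]$ conjugates over $K$ are pairwise non-isogenous over $\overline K$. We allow $L=K$. Every $R\in\cR$ has $\End_K R=\Z$ and exactly one principal polarization. For a number field $L$, let $\kappa_L>0$ be the constant such that there are asymptotically $\kappa_LX^{10}$ elliptic curves over $L$ with $H\le X$ (see Lemma~\ref{elliptic}). Our main result is the following.

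\begin{theorem}\label{main}
Assume Vojta's inequality. For every number field $K$ and every $g\ge1$ there is an $\eta>0$ with the following properties.
\begin{enumerate}
\item[(a)] There is a polynomial $P$ of degree $g-1$, with leading coefficient $10^{g-1}\kappa_K^{\,g}/(g!\,(g-1)!)$, such that
\[ N_g(X)=X^{10}P(\log X)+O(X^{10-\eta}). \]
All but a proportion $O(1/\log X)$ of these abelian varieties are isomorphic over $K$ to products of elliptic curves.
\item[(b)] The number that are simple over $K$ is $\kappa_{K,g}X^{10}+O(X^{10-\eta})$, where
\[ \kappa_{K,g}=\sum_{[L:K]=g}\frac{\kappa_L}{\#\Aut(L/K)\,(\Nm\fd_{L/K})^5}. \]
The sum is over isomorphism classes of extensions, and $\fd_{L/K}$ is the relative discriminant. All but $O(X^{10-\eta})$ of these simple abelian varieties lie in $\cR$.
\item[(c)] If $g\ge2$, the number that are geometrically simple is $O(X^{10-\eta})$.
\end{enumerate}
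The same statements hold for isomorphism classes of principally polarized abelian varieties, possibly with different lower coefficients in $P$.
\end{theorem}

The exponent should be thought of as $10=12\cdot\frac56$. A bad prime $p$ adds at least $\frac1{12}\log p$ to the height, so the product of the bad primes is at most about $X^{12}$. Vojta's inequality will show that the number of abelian varieties on a subvariety of the moduli space is at most about this product divided by the log canonical height. We then prove that, on every subvariety, the log canonical height cancels a sixth of each of the cheapest primes. Finally, most of the height can be spent on the cheapest primes only if $A$ has a direct factor in $\cR$.

To make the last point precise, call $A$ {\em residual} if none of its isotypic components over $K$ both lies in $\cR$ and is a direct factor of $A$. Most of the paper goes toward showing that only $O(X^{10-\eta})$ abelian varieties are residual.

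We will use the following facts, where implied constants depend only on dimensions and degrees. The height is additive on products, and for $A/K$ and $A'/L$,
\begin{gather}
h(A)\ge[K:\Q]\hst(A)\ge-O(1),\qquad h(A_L)\le[L:K]h(A),\notag\\
h(\Res_{L/K}A')=h(A')+\tfrac12\dim A'\cdot\log\Nm\fd_{L/K}.\label{res}
\end{gather}
Formula \eqref{res} holds because N\'eron models and Lie algebras commute with Weil restriction. Silverman's formula \cite{Sil} and \cite[Lemma 2]{Hor} give, for an elliptic curve $E$,
\begin{equation}\label{disc} \log\Nm\Delta_E^{min}\le12h(E)+O(1). \end{equation}
Put $\cL(A)=\log(2+|h(A)|)$. The isogeny theorem of Masser and W\"ustholz \cite{MW,GR} says that if $A'$ is $K$-isogenous to $A$, there is a $K$-isogeny $A\to A'$ of degree $e^{O(\cL(A))}$. It follows that
\begin{equation}\label{isog} h(A')=h(A)+O(\cL(A)),\qquad \#\{A' \mid A'\text{ is $K$-isogenous to }A\}\le e^{O(\cL(A))}. \end{equation}

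\section{The cost of a bad prime}\label{cost}

For a positive semidefinite integral quadratic form $Q$ on $\Z^r$, let
\[ I(Q)=\int_{\R^r/\Z^r}\min_{y\in\Z^r}Q(x+y)\,dx. \]
By integral we mean that the Gram matrix is integral. The sum of $r$ squares is denoted $\mathbf 1_r$, so $I(v\mathbf 1_r)=vr/12$. A ball has the least second moment among sets of given volume, which gives $I(Q)\ge r/(2\pi e)$ whenever $Q$ is definite.

If $B$ is principally polarized and semistable at $\fp$, the monodromy pairing is a positive definite integral form $Q_\fp(B)$ whose rank is the toric rank at $\fp$. We call $\fp$ {\em cubic} for $B$ if $B$ is semistable at $\fp$ and $Q_\fp(B)\cong\mathbf 1_r$ for some $r\ge1$.

\begin{lemma}\label{moment}
Let $B$ be a semistable principally polarized abelian variety of dimension $n$ over a number field $k$. Then
\[ \frac1{[k:\Q]}\sum_\fp I(Q_\fp(B))\log\Nm\fp\le\hst(B)+O_n(1). \]
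There is an $\eta_n\in(0,1)$ such that, if $B_{\overline k}$ contains no elliptic curve, then $\hst(B)$ may be replaced by $(1-\eta_n)\hst(B)$.
\end{lemma}

\begin{proof}
Let $h'(\Theta)\ge0$ be the N\'eron--Tate height of a symmetric theta divisor. By the formula of de Jong and Shokrieh \cite[Theorem A]{dJS}, $\hst(B)$ is the sum of the left side, of $2nh'(\Theta)$, of nonnegative archimedean terms, and of a constant depending on $n$. This gives the first claim.

Both sides are additive, so for the second claim we may enlarge $k$ and suppose that $B$ is geometrically indecomposable as a polarized variety, with $n\ge2$. Then $\Theta$ is irreducible of degree $n!$, generates $B$ and has trivial stabilizer. The gap principle of Gao, Ge and K\"uhne \cite[Theorem 1.2]{GGK} gives a $c_n>0$ such that the points of $\Theta$ of N\'eron--Tate height at most $c_n\max(1,\hst(B))$ are not Zariski dense. By Zhang's inequality \cite{Zha}, $nh'(\Theta)$ is at least the essential minimum of $\Theta$, and hence at least $c_n\max(1,\hst(B))$.
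\end{proof}

For any $A/K$, let
\[ s(A)=\sum\log\Nm\fp, \]
summed over the primes at which $A$ is semistable of toric rank one. We obtain a principal polarization from Zarhin's trick. It matters that these primes then give the form $\mathbf 1_8$ and not $E_8$, since $I(E_8)<8/12$.

\begin{lemma}\label{zarhin}
For every $A/K$ there is a principally polarized $B/K$, isogenous over $K$ to $A^8$, such that at each prime $\fp$ counted in $s(A)$ we have $Q_\fp(B)\cong v_\fp\mathbf 1_8$ for some integer $v_\fp\ge1$. If $A$ is principally polarized, we can take $B=A^8$ with the product polarization.
\end{lemma}

\begin{proof}
The last claim is clear. In general, replace $A$ by a member of its $K$-isogeny class carrying a polarization $\phi$ of least possible degree. The exponent $m$ of $\ker\phi$ is then squarefree. Indeed, if the $\ell$-part $G$ of $\ker\phi$ had exponent $\ell^k$ with $k\ge2$, then $\ell^{k-1}G$ would be a nonzero isotropic subgroup defined over $K$, and $\phi$ would descend to the quotient.

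Put $\psi=m\phi^{-1}:A^\vee\to A$. Writing $m-1$ as a sum of four squares gives a matrix $J\in M_4(\Z)$ with $J^TJ=JJ^T=m-1$. On $B=A^4\times(A^\vee)^4$ the symmetric homomorphism
\[ \begin{pmatrix}\phi&J^T\\ J&\psi\end{pmatrix}:B\to B^\vee\qquad\text{has inverse}\qquad\begin{pmatrix}\psi&-J^T\\ -J&\phi\end{pmatrix}. \]
Its pullback to $A^8$ under $(1,\phi)$ is $\phi$ times the positive definite matrix $\left(\begin{smallmatrix}1&J^T\\ J&m\end{smallmatrix}\right)$, so it is a principal polarization.

At a prime counted in $s(A)$, the character groups of $A$ and $A^\vee$ have rank one. Choose generators pairing to $v_\fp>0$. Then $\phi$ and $\psi$ act by positive integers $a$ and $b$ with $ab=m$, and $Q_\fp(B)$ has matrix $v_\fp\left(\begin{smallmatrix}a&J^T\\ J&b\end{smallmatrix}\right)$. The second factor is unimodular, and it is odd because $m$ is squarefree. The only odd positive definite unimodular form of rank $8$ is $\mathbf 1_8$.
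\end{proof}

For a principally polarized $B/\Q$, define the {\em weight}
\[ w(B)=\sum_{p\text{ bad}}\log p-\frac16\sum_{p\text{ cubic}}\log p. \]

\begin{lemma}\label{weight}
Let $A/\Q$ have dimension $g$, and let $B$ be as in Lemma~\ref{zarhin}. Then
\[ w(B)\le9h(A)+\tfrac1{12}s(A)+O(\cL(A)). \]
\end{lemma}

\begin{proof}
Write $h(B)=\hst(B)+\sum_pc_p\log p$, where $c_p\ge0$ is the base change conductor. We first show that $c_p\ge8/6$ if $p>2g+1$ and $B$ is not semistable at $p$, following Edixhoven \cite{Edi}. Over the strict henselization at $p$, the variety $B$ becomes semistable over a tame extension of some degree $e$, with Galois group $\mu_e$ and uniformizer $\pi=p^{1/e}$. The Lie algebra of the new N\'eron model has a basis of vectors $f_i$ on which $\zeta\in\mu_e$ acts by $\zeta^{-k_i}$, with $0\le k_i<e$. The Lie algebra of the old model maps into the invariants, which are spanned by the $\pi^{k_i}f_i$. Hence $c_p\ge\sum k_i/e$.

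Now consider the action of $\mu_e$ on the toric part of the new special fiber, and on the de Rham cohomology of its principally polarized abelian part. This shows that a generator of tame inertia has characteristic polynomial $\prod_i(x-\zeta_e^{k_i})(x-\zeta_e^{-k_i})$ on the Tate module of $B$. As $B$ is isogenous to $A^8$, this is the eighth power of an integral polynomial, and it has a root of some order $m\ge2$. If $m=2$, at least four of the $k_i/e$ equal $1/2$. If $m\ge3$, the largest $k<m/2$ prime to $m$ satisfies $k\ge m/6$, and at least eight of the $k_i/e$ equal $k/m$ or $1-k/m$. In both cases $c_p\ge8/6$.

Let $n_1$ be the sum of $\log p$ over the primes counted in $s(A)$ that have $v_p=1$. These are cubic, with $I(Q_p(B))=8/12$. Let $n_2$ be the sum over the other bad primes. If such a prime is semistable, then either $v_p\ge2$ and $I(Q_p(B))\ge8/6$, or $Q_p(B)$ has rank at least $16$ and $I(Q_p(B))\ge16/(2\pi e)>8/9$. Apply Lemma~\ref{moment} over a field where $B$ is semistable, and use \eqref{isog}. We get
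\[ \tfrac1{12}n_1+\tfrac19n_2\le\tfrac18h(B)+O(1)=h(A)+O(\cL(A)). \]
Finally, $w(B)\le\frac56n_1+n_2=9(\frac1{12}n_1+\frac19n_2)+\frac1{12}n_1$, and $n_1\le s(A)$.
\end{proof}

For a typical elliptic curve $s$ is close to $12h$. This cannot happen for a residual abelian variety.

\begin{prop}\label{strict}
There is an $\eta=\eta(g)>0$ such that every residual $A/K$ of dimension $g$ satisfies
\[ s(A)\le12(1-\eta)h(A)+O(\cL(A)). \]
\end{prop}

\begin{proof}
Let $K'$ be the field of definition of all endomorphisms of $A$. Its degree over $K$ is bounded in terms of $g$. At a semistable prime, inertia acts on $\End A_{\overline K}$ both unipotently and through a finite group, so $K'/K$ is unramified there. Thus $s(A_{K'})\ge[K':K]s(A)$, while $h(A_{K'})\le[K':K]h(A)$, and it is enough to prove the bound for $A_{K'}$.

Each prime counted in $s(A_{K'})$ is bad for exactly one isotypic component $C$ of $A_{K'}$. Let $s_C$ be the share of $C$. The heights of the components add up to $h(A_{K'})+O(\cL(A))$, so it suffices to prove
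\[ s_C\le12(1-\eta)h(C)+O(\cL(A)). \]
Since $h(C)$ is bounded below, we may assume $s_C>0$. Then $C$ has toric rank one somewhere, so it is geometrically simple and has no complex multiplication. If $\dim C\ge2$, apply Lemma~\ref{zarhin} to $C$ and then the second part of Lemma~\ref{moment}. This gives $\frac8{12}s_C\le8(1-\eta_{8\dim C})h(C)+O(\cL(A))$, as required.

Suppose $C=E$ is an elliptic curve, and let $A'$ be the sum of the other components. We claim that $G=E\cap A'$ is nonzero. Otherwise the projection to $E$ is a central idempotent of $\End A_{\overline K}$. Its distinct Galois conjugates are orthogonal, and their sum cuts out a direct factor of $A$ which is an isotypic component over $K$ and lies in $\cR$. This contradicts the assumption that $A$ is residual.

Let $\ell$ be a prime dividing $\#G$. Every isogeny $A_{K'}\to E\times A'$ kills $G$, so $\log\ell=O(\cL(A))$ by the isogeny theorem. There are two cases.

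If $E[\ell]\subseteq G$, then $E[\ell]\subseteq A'$ is unramified at each $\fp\nmid\ell$ counted in $s_C$, because $A'$ has good reduction there. By the theory of the Tate curve, $\ell$ divides the valuation of $\Delta_E^{min}$ at $\fp$. So \eqref{disc} gives $2s_C\le12h(E)+O(\cL(A))$.

Otherwise $G[\ell]$ is the kernel of an isogeny $E\to E'$ of degree $\ell$ over $K'$. At a multiplicative prime the valuations of the two minimal discriminants are in the ratio $\ell^{\pm1}$, so their sum is at least $3$. Now \eqref{disc} gives $3s_C\le24h(E)+O(\cL(A))$. In both cases any $\eta\le1/3$ will do.
\end{proof}

\section{Subvarieties of the moduli space}\label{subvar}

In this section we work over $\C$. A {\em modular pair} $(V,D)$ is a smooth connected projective variety with an snc divisor, together with a principally polarized abelian scheme with level $3$ structure over $V\setminus D$ whose moduli map is generically finite onto its image. The monodromy around a component $D_j$ is unipotent, and is given by a positive semidefinite form $Q_j$ with $Q_j/3$ integral. Call $D_j$ {\em cubic} if $Q_j/3$, modulo its kernel, is isomorphic to $\mathbf 1_r$ for some $r\ge1$. Let $\Dc$ be the sum of the cubic components.

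It is known that $K_V+D$ is big \cite{Zuo}. We need to remove a definite part of the boundary, independent of $V$.

\begin{theorem}\label{psef}
For every modular pair, $K_V+D-\frac12\Dc$ is pseudo-effective.
\end{theorem}

The coefficient is sharp, since the modular curve $X(3)$ is a line with four cubic cusps. We first record the geometric form of Lemma~\ref{moment}.

\begin{lemma}\label{curve}
Let $C$ be a smooth projective curve carrying a semistable family of principally polarized abelian varieties, with Hodge bundle $\cE$ and monodromy forms $Q_c$ at the points $c\in C$. Then $\deg\cE\ge\sum_cI(Q_c)$.
\end{lemma}

\begin{proof}
Let $n$ be the relative dimension and $N$ an even integer. Both sides scale in the same way under finite covers. So we may assume that the squares of the theta constants $\theta[a,b]$, for $a,b$ in a set of representatives of $(\frac1N\Z/\Z)^n$, are sections of $\det\cE$. A change of symplectic basis permutes these up to roots of unity. In a basis adapted to $c$, the Fourier expansion shows that $\theta[a,b]^2$ vanishes at $c$ to order at least $\min_{y\in\Z^n}Q_c(a+y)$. On one smooth fiber, the proportion of $N$-torsion points lying on the theta divisor tends to $0$. Hence all but $o(N^{2n})$ of the sections are nonzero. Average their numbers of zeros and let $N\to\infty$.
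\end{proof}

We will twice use the following result of Campana and P\u aun \cite[Theorem 1.4]{CP}. Let $V$ be smooth and projective, let $\Delta$ be a rational boundary with snc support, and let $\cT$ be the orbifold tangent bundle of $(V,\Delta)$ on an adapted Galois cover. Suppose that $\cF\subseteq\cT$ is saturated and Galois invariant, and that with respect to some movable class on $V$,
\[ \mu_{\min}(\cF)>\max\big(0,\tfrac12\mu_{\max}(\cT/\cF)\big). \]
Then $\cF$ comes from a foliation on $V$ with algebraic leaves, and $K_V+\Delta$ is not pseudo-effective on the closure of a general leaf.

\begin{proof}[Proof of Theorem~\ref{psef}]
Write $\Delta=D-\frac12\Dc$, and take a counterexample of least dimension $d\ge1$. We may replace $V$ by a higher birational model, adding the exceptional divisors to $D$, because the new $K_V+\Delta$ pushes forward to the old one. If $V\to Z$ is a nonconstant morphism, a component of a general fiber is a modular pair with the induced monodromy forms. By minimality,
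\begin{equation}\label{fibers} K_V+\Delta\text{ is pseudo-effective on the general fibers of every nonconstant }V\to Z, \end{equation}
and the same holds on all higher models.

{\em Step 1: finding a curve.} For a small ample $\Q$-divisor $A$, the class $K_V+\Delta+A$ is not pseudo-effective, and $\Delta+A$ is equivalent to a klt boundary. By \cite[Corollary 1.3.3]{BCHM} there is a birational contraction $V\dashrightarrow V_0$ to a Mori fiber space $V_0\to Z$ for this class. Passing to a higher model, assume that $V\to V_0$ is a morphism. A general complete intersection curve in a general fiber of $V_0\to Z$ lies in the open set over which $V\to V_0$ is an isomorphism, and $K_V+\Delta$ has negative degree on it. By \eqref{fibers}, $Z$ is a point. Let $\alpha$ be the class of such a curve on $V$.

Let $V'\to V$ be an adapted Galois cover and $\cT$ the orbifold tangent bundle on it. This is obtained from the pullback of $\cT_V(-\log D)$ by adjoining $z^{-1/2}\cdot z\partial_z$ along each cubic component $\{z=0\}$. It has positive $\alpha$-degree, and we claim that it is $\alpha$-semistable. If not, the theorem of Campana and P\u aun applies to its maximal destabilizing subsheaf, and gives a foliation of rank less than $d$ with algebraic leaves. Pass to a higher model on which the leaves are the fibers of a morphism. Exceptional divisors have degree zero on the pullback of $\alpha$, so no slope changes. The theorem therefore applies again, and contradicts \eqref{fibers}.

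Now apply the restriction theorem for semistable sheaves on normal varieties \cite{Fle} to the normalization of $V_0$ in $\C(V')$. We obtain a general smooth curve $C\subseteq V'$ on which $\cT$ is semistable of slope $\mu>0$. Its image in $V$ meets $D$ only at smooth points of $D$. From now on all bundles are restricted to $C$.

{\em Step 2: finding a vector field.} At a point $c\in C$ above $\Dc$, write $a(\xi)$ for the coefficient of $z^{-1/2}\cdot z\partial_z$ in a local section $\xi$ of $\cT$. We claim that, after replacing $C$ by a finite cover, there is a line subbundle $M\subseteq\cT$ of positive degree on which $a$ does not vanish at any such $c$. For $d=1$ take $M=\cT$. For $d\ge2$, consider the bundle of lines in $\cT$, with $\zeta=c_1(\OO(1))$ and fiber class $F$. We have $\zeta^d=-d\mu$, and semistability makes $\zeta+(\mu+\epsilon)F$ ample. On a general complete intersection of $d-1$ multiples of this class, the degree of $\OO(-1)$ is a positive multiple of $d\mu-(d-1)(\mu+\epsilon)$, which is positive for small $\epsilon$. This curve misses the finitely many loci $\{a=0\}$, since they have codimension two. The claim follows. The bundle $\cT$ remains semistable on the cover.

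{\em Step 3: comparing degrees.} Let $\cE$ be the Hodge bundle on $C$. We use two standard consequences of the semistability of the associated Higgs bundle \cite{Sim}. First, $\cE^\vee$ has no subsheaf of positive degree. Second, a subsheaf of $\cE$ killed by the Kodaira--Spencer map of the family over $C$ has degree at most $0$.

The Kodaira--Spencer map $\theta$ of $V$ attaches to each section of $\cT_V(-\log D)$ a symmetric map $\cE\to\cE^\vee$, and it is generically injective. On $\cT$ it has poles above $\Dc$. At such a point $c$, let $t$ be a local parameter, let $2k_c$ be the order of $z$, and let $r_c$ be the rank of the monodromy. The residue of $\theta$ has rank $r_c$, so
\begin{equation}\label{pole} \theta(\xi)=a(\xi)\,t^{-k_c}S_c+(\text{regular}), \end{equation}
where $S_c$ is a matrix over $\OO_{C,c}$ of rank at most $r_c$ that does not depend on $\xi$.

Let $\cK\subseteq\cE$ be the subbundle killed by $\theta(M)$. It is not all of $\cE$. Since $a$ is a unit on $M$, \eqref{pole} shows that $t^{-k_c}S_c$ is regular on $\cK$. Hence $\theta:\cT\otimes\cK\to\cE^\vee$ has no poles at all. If $\cK$ had a semistable subsheaf $\cK'$ of positive slope, then $\cT\otimes\cK'$ would be semistable of positive slope, and would map to zero in $\cE^\vee$ by the first fact. This contradicts the second fact. So $\deg\cK\le0$.

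On $\cE/\cK$ the symmetric form $\theta(M)$ is generically nondegenerate. By \eqref{pole} its determinant has a pole of order at most $r_ck_c$ at $c$. Therefore
\[ 2\deg\cE<2\deg(\cE/\cK)+\operatorname{rank}(\cE/\cK)\deg M\le\sum_cr_ck_c. \]
But the monodromy form at $c$ is $6k_c\mathbf 1_{r_c}$, so Lemma~\ref{curve} gives $2\deg\cE\ge\sum_cr_ck_c$. This is a contradiction.
\end{proof}

\section{Lattices of tangent vectors}\label{lattices}

From now on we assume Vojta's inequality. A {\em pair} $(Y,D)$ is a smooth irreducible projective variety over $\Q$ with an snc divisor. Choose a smooth model away from finitely many primes, and continuous norms on $\cT_Y(-\log D)$ at the remaining places. For $y\in(Y\setminus D)(\Q)$, the vectors of norm at most $1$ at all finite places form a Euclidean lattice $\Lambda^0(y)\subseteq T_yY$. Writing $\deg$ for minus the logarithm of the covolume, we have $\deg\Lambda^0(y)=-h_{K_Y+D}(y)+O(1)$.

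At a prime $p$ of the smooth model, let $z_j$ be local equations for the components of $D$ through $y\bmod p$, and put
\[ e_p(y)=\sum_jv_p(z_j(y))\,z_j\frac{\partial}{\partial z_j}\ \in\ \Lambda^0(y)/p\Lambda^0(y). \]
This vector is characterized by $(du/u)(e_p(y))\equiv v_p(u(y))\pmod p$ for every function $u$ that is invertible off $D$ near $y\bmod p$. The same definition makes sense for a point over a number field, at a place unramified over $p$. Let $\Lambda(y)$ be the lattice generated by $\Lambda^0(y)$ and all the $p^{-1}e_p(y)$.

Let $f:Y\to Y'$ be a morphism with $f^{-1}(D')\subseteq D$. By the characterization, $df$ sends $e_p(y)$ to $e_p(f(y))$ for all $p$ outside a fixed finite set. So $df$ has bounded norm, and after multiplication by a fixed integer it maps $\Lambda(y)$ into $\Lambda(f(y))$. Such fixed integers change degrees by $O(1)$, and we suppress them.

We will need the weak toroidalization theorem \cite[Theorem 1.1]{ADK}. After projective birational modifications of source and target, a dominant morphism of irreducible projective varieties over $\Q$ becomes a morphism of pairs $f:(Y,D)\to(Y',D')$ for which $f^*\Omega_{Y'}(\log D')$ is a subbundle of $\Omega_Y(\log D)$. Moreover, $D$ can be made to contain the preimage of any given proper closed subset.

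To avoid tracking exceptional sets, fix a nonprincipal ultrafilter on the positive integers and a sequence $X=(X_i)$ tending to infinity. All objects now depend on $i$, and statements are meant to hold for almost all $i$. For a real sequence $a$, let $\lm a$ be the limit of $a_i/\log X_i$ along the ultrafilter. A {\em point} of a fixed projective variety $Y$ is a sequence $y$ of rational points with $\lm{h(y)}<\infty$ for an ample height $h$. It is {\em generic} if it avoids each fixed proper closed subset. Every point is generic in a unique irreducible closed subvariety, which we call its {\em locus}, and generic points lift to all birational models.

If $y$ meets $D$ at $p$ but $e_p(y)=0$, then it does so with multiplicity at least $p$. Such primes have $\sum p\log p\ll\log X$, and so $\sum\log p=o(\log X)$. Vojta's inequality therefore gives
\begin{equation}\label{degree} \lm{\deg\Lambda(y)}\ge0\quad\text{for every generic point $y$ of a pair.} \end{equation}
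We strengthen this from the covolume to each successive minimum.

\begin{lemma}\label{short}
If $y$ is a generic point of a pair, then for every $\epsilon>0$ all successive minima of $\Lambda(y)$ are at most $X^\epsilon$.
\end{lemma}

\begin{proof}
First suppose that $D$ is empty. If the lemma fails, then by transference the dual lattice has a nonzero vector $\omega$ with $\lm{\log\|\omega\|}<0$. It gives a point of the bundle of lines in $\Omega_Y$ at which the tautological subbundle $\mathcal G$ has $\lm{h_{\mathcal G}}>0$. This point has finite height, since a twist of $\mathcal G^{-1}$ by a bundle from $Y$ is ample. Replacing $Y$ by a resolution of its locus, we may assume that there is a nonzero map $\mathcal G\to\Omega_Y$ with $\lm{h_{\mathcal G}(y)}>0$.

The functional $\alpha=\lm{h_\bullet(y)}$ on line bundles over $Y_{\overline\Q}$ is Galois invariant, and it is nonnegative on effective divisors because $y$ is generic. So it is a movable class. Let $\cF\subseteq\cT_Y$ be the part of the Harder--Narasimhan filtration with positive slopes; it may be zero. All slopes of $\cT_Y/\cF$ are at most $0$, and the existence of $\mathcal G$ shows that one is negative. If $k$ is the rank of this quotient, the line bundle $\mathcal N=\det(\cT_Y/\cF)^\vee\subseteq\Omega_Y^k$ thus has $\alpha(\mathcal N)>0$.

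By the theorem of Campana and P\u aun, $\cF$ is the relative tangent sheaf of a dominant rational map to a variety of dimension $k$. This map is defined over $\Q$, since $\cF$ is. Toroidalize it to $f:(Y',D')\to(Z,D_Z)$ with $Y'$ above $Y$. Let $y'$ be the lift of $y$, and let $z=f(y')$. The map
\[ \mathcal N|_{Y'}\to\Omega^k_{Y'}\to\Omega^k_{Y'}(\log D') \]
factors through the subbundle $f^*\OO(K_Z+D_Z)$. Let $p$ be a large prime with $e_p(z)\ne0$. Modulo $p$, contraction with $e_p(y')$ kills every regular form, but does not kill a generator of this subbundle. So the map $\mathcal N|_{Y'}\to f^*\OO(K_Z+D_Z)$ vanishes at $y'\bmod p$. It does not vanish at $y'$, and it follows that
\[ \alpha(\mathcal N)\le\Big\langle h_{K_Z+D_Z}(z)-\sum_{e_p(z)\ne0}\log p\Big\rangle=-\lm{\deg\Lambda(z)}\le0, \]
which is a contradiction.

For general $D$ we extract approximate roots, as in \cite{Voj00}. Cover $Y$ by finitely many open sets, on each of which $\Omega_Y(\log D)$ has a basis of forms $du/u$ with $u$ invertible off $D$. Let $u_1,\dots,u_m$ be the values at $y$ of all these functions, and fix a large integer $k$. Removing the largest $k$th powers from numerators and denominators, write
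\[ u_j=\pm(b_j/c_j)^k\prod_\nu N_\nu^{\nu_j}. \]
Here $\nu$ runs over the nonzero vectors in $\Z^m$ with all $|\nu_j|<k$, and the $N_\nu$ are squarefree and pairwise coprime. Also let $q_j$ be a power of $2$ with $1\le|u_j|/q_j^k<2^k$. The integer $R=\prod b_jc_j$ and the numbers $q_j^{\pm1}$ are at most $X^{O(1/k)}$.

Let $Y'$ be a resolution of the locus of $(y,N_\nu,b_j,c_j,q_j,u_j/q_j^k)$ in the product of $Y$ with copies of $\PP^1$. Give it the empty divisor, and let $y'$ be the resulting generic point. The relations above hold identically on $Y'$. For $\xi\in\Lambda(y')$, the numbers $dN_\nu(\xi)$, $db_j(\xi)$ and $dc_j(\xi)$ are integers. So at $p\nmid R$ the vector $((du_j/u_j)(\xi))_j$ lies in
\[ \Z_p^m+\Z_p\,p^{-1}(v_p(u_j))_j, \]
and at $p\mid R$ it lies in $R^{-1}\Z_p^m$. The coordinates $q_j$ and $u_j/q_j^k$ show that its real length is at most $X^{O(1/k)}\|\xi\|$. Thus $R$ times the surjection $T_{y'}Y'\to T_yY$ maps $\Lambda(y')$ into $\Lambda(y)$, with norm at most $X^{O(1/k)}$. Apply the first case to $y'$ and take $k$ large.
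\end{proof}

\section{Counting points by their tangent vectors}

We keep the conventions of the last section. A sequence $S=(S_i)$ of nonempty finite sets of rational points is {\em generic} if it avoids each fixed proper closed subset and its elements have height $O(\log X)$ uniformly. The next lemma says that such a set has no more elements than its tangent lattices have short vectors.

\begin{lemma}\label{hash}
Let $S$ be a generic set on a pair $(Y,D)$ and let $b\ge0$. If $\deg\Lambda(y)\le b\log X+O(1)$ for all $y\in S$, then $\lm{\log\#S}\le b$.
\end{lemma}

\begin{proof}
Let $d=\dim Y$, and suppose that $\lm{\log\#S}>b+(d+2)\epsilon$ for some $\epsilon>0$. Call a vector {\em short} if its length is at most $X^\epsilon$. By Lemma~\ref{short}, each $\Lambda(y)$ has at most $X^{b+(d+1)\epsilon}$ short vectors.

Fix a dense open set $U\subseteq Y\setminus D$ with \'etale coordinates $t_1,\dots,t_d$, and consider the primes $\ell$ between $X^{b+(d+2)\epsilon}$ and twice this number. Each $y\in S$ reduces outside $U$ at only $O(1)$ of them. So we can choose $\ell$ such that at least half of $S$ reduces into $U$. For such $y$, no nonzero short vector lies in $\ell\Lambda(y)$, because there are fewer than $\ell$ short vectors. Choose $a\in\{1,\dots,\ell\}^d$ at random and put $f=\sum a_jt_j$. Each nonzero short vector satisfies $df(\xi)\equiv0\pmod\ell$ with probability $1/\ell$. Hence for some $a$, at least a quarter of the $y\in S$ reduce into $U$ and satisfy
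\begin{equation}\label{long} 0\ne\xi\in\Lambda(y),\quad df(\xi)\equiv0\!\!\pmod\ell\quad\Longrightarrow\quad\|\xi\|>X^\epsilon. \end{equation}
Since $\#S/\ell\to\infty$, there is a $c\in\{1,\dots,\ell\}$ such that the set $S'$ of these $y$ with $f(y)\equiv c\pmod\ell$ has size tending to infinity.

Modulo the ultrafilter, $S'$ has uncountably many points. Only countably many points have coordinates algebraic over a given finitely generated subfield of the ultrapower of $\Q$. So for any fixed $m$ we can choose $y_1,\dots,y_m\in S'$ successively so that the locus of
\[ w=(\ell,a,c,y_1,\dots,y_m)\in(\PP^1)^{d+2}\times Y^m \]
has dimension at least $m$. Regard $\ell$, $a_j$, $c$ and $g_j=f(y_j)-c$ as rational functions on this locus. Resolve it to a pair whose divisor contains the preimages of $D$, and the zeros and poles of those of these functions that are nonzero.

Let $\Lambda'\subseteq\Lambda(w)$ be the kernel of $(d\ell/\ell,da_j/a_j,dc/c)$. This map has bounded norm and takes values in $(\ell c\prod a_j)^{-1}\Z^{d+2}$. So $\lm{\deg(\Lambda(w)/\Lambda')}\le C$ for a constant $C$ independent of $m$, and \eqref{degree} gives $\lm{\deg\Lambda'}\ge-C$.

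Now let $\xi\in\Lambda'$ be nonzero, with images $\xi_j\in\Lambda(y_j)$. Some $\xi_j$ is nonzero, since $w$ is generic. The form $d\ell/\ell$ vanishes on $\xi$ and takes the value $1$ on $e_\ell(w)$, so $\xi$ lies in $\Lambda^0(w)\otimes\Z_\ell$. Therefore
\[ df(\xi_j)=dg_j(\xi)\in g_j\Z_\ell\subseteq\ell\Z_\ell, \]
and this is also true if $g_j$ vanishes identically. By \eqref{long}, $\|\xi\|\gg X^\epsilon$. The rank of $\Lambda'$ is at least $m-d-2$, so Minkowski's theorem gives $\lm{\deg\Lambda'}\le-\epsilon(m-d-2)$. For large $m$ this is a contradiction.
\end{proof}

An abelian variety over $\Q$ acquires a level structure only over an extension, and we must also distinguish its twists. So we need a version that counts a point together with a field. Let $V$ be a smooth irreducible projective variety over a number field $k$, with an snc divisor $D$. For $x\in(V\setminus D)(L)$, let $N(L,x)$ be the product of the rational primes that ramify in $L$ or lie below a place where $x$ meets $D$. Heights of algebraic points are absolute.

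\begin{prop}\label{points}
Let $\psi:V\setminus D\to\PP^m_\Q$ be a morphism that is generically finite onto its image, and fix $n$, $C$ and $\epsilon>0$. There is a proper closed subset $Z\supseteq D$ such that there are $O(X^{1+\epsilon})$ choices of a field $k\subseteq L\subseteq\overline\Q$ with $[L:\Q]=n$ and a point $x\in(V\setminus Z)(L)$ satisfying
\[ \psi(x)\in\PP^m(\Q),\qquad h(x)\le C\log X,\qquad\log N(L,x)-h_{K_V+D}(x)\le\log X. \]
\end{prop}

\begin{proof}
Suppose not. There are only countably many closed subsets, so we obtain a sequence $X\to\infty$ and sets of at least $X^{1+\epsilon}$ such $(L,x)$ that avoid each fixed proper closed subset of $V$.

We record $L$ by choosing a generator. Since $N(L,x)\le X^{O(1)}$, the absolute discriminant $d_L$ is at most $X^{O(1)}$, and so are the successive minima of $\OO_L$. Fix a large $C_1$ and define $\beta_L$ by $\beta_L^n=X^{C_1}d_L^{1/2}$. There are then $\gg X^{C_1}$ elements $a\in\OO_L$ that generate $L$ over $\Q$ and have all conjugates at most $\beta_L$ in absolute value. To $(L,x,a)$ attach the rational point $y\in\PP^m\times\PP^n$ given by $\psi(x)$ and the minimal polynomial of $a$. This determines $(L,x,a)$ up to $O(1)$ choices, so the set $S$ of all such $y$ has $\lm{\log\#S}\ge1+\epsilon+C_1$.

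Take a minimal closed subset $Y$ for which $S\cap Y$ still satisfies this inequality. Then $Y$ is irreducible, and each of its proper closed subsets contains a proportion $o(1)$ of $S\cap Y$. By a diagonal argument, at least half of $S\cap Y$ forms a generic set in $Y$. Over a dense open subset of $Y$, the equations relating $x$ and $a$ to $y$ define a finite cover inside $Y\times V\times\PP^1$. Let $Y'$ be the closure of an irreducible component containing a positive proportion of the points $(y,x,a)$, and discard the others.

Toroidalize $Y'\to Y$, with the divisor on $Y'$ containing the preimages of $D$ and of $\infty\in\PP^1$. The logarithmic tangent bundle of $Y'$ is then the pullback of that of $Y$. So each $\xi\in T_yY$ has images $\xi_x\in T_xV$ and $\xi_a\in L$, and at every infinite place $\|\xi_x\|\ll\|\xi\|$ and $|\xi_a|\ll\beta_L\|\xi\|$.

Let $\Lambda'\subseteq\Lambda(y)$ be generated by $\Lambda^0(y)$ and the $p^{-1}e_p(y)$ with $p\nmid N(L,x)$. Its index is at most $N(L,x)$. A place $v$ above such a $p$ is unramified, and $e_p(y)$ corresponds to $e_v(y,x,a)$. The latter maps to $e_v(x)=0$ and to $e_v(a)=0$. So for $\xi\in\Lambda'$, the vector $\xi_x$ is integral in $x^*\cT_V(-\log D)$, and $\xi_a\in\OO_L$.

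Let $\Lambda''\subseteq\Lambda'$ be the kernel of the projection to the tangent space of $\PP^m$. By genericity, $\xi\mapsto\xi_x$ induces an isomorphism $(\Lambda'/\Lambda'')\otimes L\cong T_xV$. Taking determinants, the product formula gives
\[ \deg(\Lambda'/\Lambda'')\le-h_{K_V+D}(x)+O(1). \]
Differentiating the minimal equation of $a$ shows that $\xi\mapsto\xi_a$ embeds $\Lambda''$ in $\OO_L$. Divide the norm on $\OO_L$ by $\beta_L$. Its successive minima are then at most $1$, so the degree of any sublattice is at most that of the whole lattice plus $O(1)$. Hence $\deg\Lambda''\le C_1\log X+O(1)$. Altogether,
\[ \deg\Lambda(y)\le\log N(L,x)-h_{K_V+D}(x)+C_1\log X+O(1)\le(1+C_1)\log X+O(1), \]
which contradicts Lemma~\ref{hash}.
\end{proof}

Taking $V$ to be a point, we see that
\begin{equation}\label{fields} \#\{L \mid [L:\Q]=n,\ d_L\le X\}=O(X^{1+\epsilon}). \end{equation}

\section{Bounding the number of residual abelian varieties}

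We now drop the ultrafilter and combine the last four sections.

\begin{prop}\label{byweight}
Fix $n$, $C$ and $\epsilon>0$. There are $O(X^{1+\epsilon})$ principally polarized abelian varieties $B/\Q$ of dimension $n$ with $h(B)\le C\log X$ and $w(B)\le\log X$.
\end{prop}

\begin{proof}
Choose a level $3$ structure on each $B$, giving a point $x_B$ of the fine moduli space $\mathcal A_{n,3}$. By Noetherian induction, it suffices to take an irreducible closed subvariety $V_0$ over $\overline\Q$ and prove the bound for those $B$ with $x_B$ in some dense open subset of $V_0$.

Choose a modular pair $(V,D)$ with $V\setminus D\to V_0$ proper and birational. Let $k$ be a Galois number field over which all of this, including the components of $D$, is defined. The abelian scheme extends to a semi-abelian scheme over $V$ \cite[V.6.7]{FC}. Spread everything out away from a finite set of primes, containing $3$ and the primes ramified in $k$. These primes contribute $O(1)$ below.

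Put $L=k(B[3])$, which has bounded degree, and let $x\in V(L)$ be the lift of $x_B$. Then $(L,x)$ determines $B_L$. It determines $B$ up to $O(1)$ choices, because the automorphism group of a polarized abelian variety of dimension $n$ has bounded order. The image $\psi(x)$ in the coarse moduli space without level structure is rational. Also $h(x)\ll\log X$, by Faltings' comparison of heights \cite{Fal}.

At a good prime of $B$, the field $L$ is unramified and, by properness, $x$ does not meet $D$. So
\[ \log N(L,x)\le\sum_{p\text{ bad}}\log p+O(1). \]
Now let $p$ be cubic for $B$, and let $v$ be a place of $L$ above it. Since $B$ is semistable at $p$, the ramification index of $v$ divides $3$. Let $m_j\in\frac13\Z$ be the multiplicity with which $x$ meets $D_j$ at $v$, normalized by $v(p)=1$. The monodromy pairing is compatible with pullback \cite[III.10]{FC}, so on the character lattice at $v$ we have
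\[ \mathbf 1_r=\sum_j(3m_j)(Q_j/3). \]
If $m_j>0$, both $Q_j/3$ and $\mathbf 1_r-Q_j/3$ are integral and positive semidefinite. The diagonal entries of $Q_j/3$ are therefore $0$ or $1$. A semidefinite matrix with a zero on the diagonal vanishes along that row, so $Q_j/3$ is diagonal. Some such $Q_j$ is nonzero. Hence $x$ meets a cubic component at $v$, with multiplicity at least $1/3$, and
\[ h_{\Dc}(x)\ge\frac13\sum_{p\text{ cubic}}\log p-O(1). \]

By Theorem~\ref{psef}, we have $h_{K_V+D}(x)\ge\frac12h_{\Dc}(x)-\epsilon\log X-O(1)$ outside a proper closed subset. Putting the three estimates together,
\[ \log N(L,x)-h_{K_V+D}(x)\le w(B)+\epsilon\log X+O(1), \]
and Proposition~\ref{points} finishes the proof.
\end{proof}

\begin{prop}\label{upper}
For $1\le U\le X$, there are $O(X^{9+\epsilon}U)$ abelian varieties $A/K$ of dimension $g$ with $H(A)\le X$ and $s(A)\le12\log U$. The same bound holds for principally polarized abelian varieties.
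\end{prop}

\begin{proof}
Put $A_1=\Res_{K/\Q}A$. Then $h(A_1)=h(A)+O(1)$ by \eqref{res}. Also $s(A_1)\le s(A)+O(1)$, since a prime unramified in $K$ that is counted in $s(A_1)$ lies below a prime counted in $s(A)$. Attach $B$ to $A_1$ by Lemma~\ref{zarhin}. We have $h(B)\ll\log X$, and Lemma~\ref{weight} gives
\[ w(B)\le\log(X^9U)+O(\log\log X). \]
By Proposition~\ref{byweight} there are $O(X^{9+\epsilon}U)$ possibilities for $B$.

Since $A$ is an isogeny factor of $B_K$, each $B$ leaves $O(1)$ possibilities for the isogeny class of $A$. By \eqref{isog} it leaves $(\log X)^{O(1)}$ possibilities for $A$. In the polarized case we take $B=A_1^8$, so that $A$ is a polarized direct factor of $B_K$. There are at most $2^{\dim B}$ such factors, because the decomposition of a principally polarized abelian variety into indecomposable subvarieties is unique.
\end{proof}

Proposition~\ref{strict} now gives the bound we have been aiming for.

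\begin{cor}\label{residual}
There is an $\eta=\eta(g)>0$ such that there are $O(X^{10-\eta})$ residual abelian varieties over $K$ of dimension $g$ with $H\le X$. The same holds if they are counted with a principal polarization.
\end{cor}

\section{Counting Weil restrictions of elliptic curves}

It remains to count $\cR$. We first carry the lattice point count of \cite{Hor} over to number fields, keeping track of the field.

\begin{lemma}\label{elliptic}
Let $L$ be a number field of degree $n$. The number of elliptic curves $E/L$ with $H(E)\le X$ is
\[ \kappa_LX^{10}+O_{n,\epsilon}(d_LX^{10-4/n+\epsilon}), \]
where $0<\kappa_L\ll_n1$. The error term also bounds the number of these curves that have complex multiplication, or have two conjugates over $\Q$ that are geometrically isogenous.
\end{lemma}

\begin{proof}
For a nonsingular curve $y^2=x^3+ax+b$ over $L$, put $\omega=dx/2y$. Let $\fa(a,b)$ be the fractional ideal such that $\fa(a,b)\omega$ is the module of N\'eron differentials. For $v\mid\infty$ put $n_v=[L_v:\R]$ and $\rho_v(a,b)=-n_v\log\|\omega\|_v$. Then
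\[ h(E)=\sum_{v\mid\infty}\rho_v(a,b)-\log\Nm\fa(a,b). \]
Replacing $(a,b)$ by $(t^4a,t^6b)$ multiplies $\fa$ by $t$ and adds $n_v\log|t|_v$ to $\rho_v$.

Locally, $\fa(a,b)$ is integral exactly when $(a,b)=(-c_4/48,-c_6/864)$ for an integral Weierstrass equation. Varying the coefficients $a_4$ and $a_6$ shows that this condition is invariant under translation by $12\OO\times\OO$. So the $(a,b)$ with $\fa(a,b)\subseteq\fc$ are the nonsingular points in a union of cosets of $12\fc^4\times\fc^6$. The number of cosets is $O_n(1)$, and is independent of $\fc$ by homogeneity.

The logarithmic unit lattice has first minimum $\gg_n1$. So it has a fundamental domain made of translates $\tau+\Pi$ of a parallelepiped $\Pi$ of bounded diameter containing $0$, and the number of translates is $O_n(1)$ times the regulator. Let $\Omega_\tau(X)\subseteq(L\otimes\R)^2$ be the set where
\[ (\rho_v)_v\in\tau+\Pi+(-\infty,\log X]\cdot(n_v/n)_v. \]
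Let $\fc$ run over representatives of the ideal classes, and let $w_L$ be the number of roots of unity in $L$. By M\"obius inversion over integral ideals $\fd$, the sum
\begin{equation}\label{moebius} \frac2{w_L}\sum_{\fc,\tau}\sum_\fd\mu(\fd)\,\#\{(a,b)\in\Omega_\tau(X\Nm\fc) \mid \fa(a,b)\subseteq\fc\fd\} \end{equation}
counts each curve with $H\le X$ once, except that those with $j=0$ or $1728$ get a smaller weight. There are $O_n(d_L)$ choices of $(\fc,\tau)$.

Put $X'=X/\Nm\fd$. A term of \eqref{moebius} vanishes unless $X'\gg1$, since its curves have $H\le X'$. Scaling by an element of $(L\otimes\R)^\times$ turns its region into $\Omega_0(X')$. The lattice then has first minimum $\gg1$, and its covolume is $\asymp d_L$ and depends only on $L$. The region $\Omega_0(X')$ is $\Omega_0(1)$ stretched by $X'^{4/n}$ in $a$ and by $X'^{6/n}$ in $b$.

At an infinite place, the $q$-expansions of the Eisenstein series give
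\[ \|\omega\|_v^{-1}\asymp\max(|a|_v^{1/4},|b|_v^{1/6})\,\big(\log(2+|j|_v)\big)^{-1/2}. \]
So where $|j|_v$ is about $J\ge2$ on $\Omega_0(1)$, the numbers $|a|_v$, $|b|_v$ and $J|4a^3+27b^2|_v$ are $\ll(\log J)^{O(1)}$. Integrating over $b$ first, we find that $\Omega_0(1)$ has positive volume $O_n(1)$, and that its part with some $|j|_v>J$ has volume $O(J^{-1/3})$.

The curves being counted have $h(j)\ll\log(2+X')$ by \cite{Sil}. So we may cut off the region at $|j|_v\le(2+X')^C$, with $C$ large, losing no points and only $O(1)$ of the volume. What remains lies in a box with $n$ sides $O(X'^{4/n+\epsilon})$ and $n$ sides $O(X'^{6/n+\epsilon})$. These regions and their translates form a family definable in $\R_{\mathrm{an},\exp}$, again by the $q$-expansions. For such a family, Barroero and Widmer \cite[Theorem 1.3]{BW} bound the difference between the number of lattice points and the volume divided by the covolume. Their bound is a constant times the sum of the volumes of the projections to proper coordinate subspaces, each divided by a product of successive minima. Here it is $O(X'^{10-4/n+\epsilon})$. Summing in \eqref{moebius} gives the formula, with $0<\kappa_L\ll_n1$.

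A curve with complex multiplication has $j$ in a finite set depending only on $n$. If two conjugates of $E$ are isogenous, then by the isogeny theorem their $j$-invariants satisfy a modular equation of level $O(X^\epsilon)$. In either case $(a,b)$ is a zero of one nonzero polynomial on $(L\otimes\C)^2$ of degree $O(X^\epsilon)$. For each $(\fc,\tau)$, take coordinates with respect to reduced bases of the two factors of the lattice. The points then lie in $O(1)$ grids with sides bounded as above, and these contain $O(X^{10-4/n+\epsilon})$ zeros of such a polynomial.
\end{proof}

\begin{prop}\label{restrictions}
The series $\kappa_{K,g}$ converges, and for some $\eta>0$ the number of $R\in\cR$ of dimension $g$ with $H(R)\le X$ is $\kappa_{K,g}X^{10}+O(X^{10-\eta})$.
\end{prop}

\begin{proof}
The Galois set of geometric isotypic components of $R=\Res_{L/K}E$ determines $(L,E)$ up to isomorphism. So for given $L$, each $R$ comes from exactly $\#\Aut(L/K)$ curves $E$. Put $n=g[K:\Q]$ and $\delta_L=\Nm\fd_{L/K}\asymp d_L$. By \eqref{res}, $H(R)=H(E)\delta_L^{1/2}$.

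By \eqref{fields} there are $O(U^2)$ fields with $\delta_L\le U$. Hence $\kappa_{K,g}$ converges, and the fields with $\delta_L>U$ contribute $O(U^{-3})$ to it. Summing Lemma~\ref{elliptic} over the fields with $\delta_L\le X^{1/n}$ therefore gives $\kappa_{K,g}X^{10}+O(X^{10-1/n+\epsilon})$.

Suppose instead that $\delta_L>X^{1/n}$. Every prime counted in $s(R)$ lies below a bad prime of $E$, so \eqref{disc} gives
\[ s(R)\le12h(E)+O(1)\le12\big(1-\tfrac1{2n}\big)\log X+O(1). \]
By Proposition~\ref{upper} there are $O(X^{10-1/(2n)+\epsilon})$ such $R$.
\end{proof}

\section{Conclusion of the proof of Theorem \ref{main}}

An abelian variety that is simple over $K$ either lies in $\cR$ or is residual. If it is geometrically simple of dimension at least $2$, it is residual. So (b) and (c) follow from Corollary~\ref{residual} and Proposition~\ref{restrictions}.

For (a), note that an isotypic component is a direct factor exactly when its central idempotent lies in $\End_KA$. So every $A$ decomposes canonically as
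\begin{equation}\label{decomp} A=A_0\times R_1\times\dots\times R_k, \end{equation}
where $A_0$ is residual (possibly zero), and the $R_j\in\cR$ are pairwise non-isogenous and are not isogeny factors of $A_0$. Conversely, every such product has this as its decomposition. There are no nonzero homomorphisms between the factors, so a principal polarization on $A$ amounts to one on $A_0$. The argument below thus covers both cases of the theorem at once.

We use Dirichlet series in $s$, with a formal variable $t$ recording the dimension. Write $[A]=H(A)^{-s}t^{\dim A}$. For a $K$-isogeny class $\mathcal C$ meeting $\cR$, let $z_{\mathcal C}$ be the sum of $[R]$ over $R\in\mathcal C\cap\cR$. By \eqref{decomp},
\[ \sum_A[A]=G\cdot\exp\Big(\sum_{R\in\cR}[R]\Big),\qquad G=\prod_{\mathcal C}(1+z_{\mathcal C})e^{-z_{\mathcal C}}\cdot\sum_{A_0}[A_0]\prod_{\mathcal C\mid A_0}(1+z_{\mathcal C})^{-1}, \]
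where $\mathcal C\mid A_0$ means that $\mathcal C$ is an isogeny factor of $A_0$.

We claim that the coefficients of $1,t,\dots,t^g$ in $G$ converge absolutely at some real $s<10$. Let $H_{\mathcal C}$ be the least height in $\mathcal C\cap\cR$. By \eqref{isog}, the coefficient of $z_{\mathcal C}$ is $O(H_{\mathcal C}^{-s+\epsilon})$. By Proposition~\ref{restrictions}, there are $O(X^{10})$ classes with $H_{\mathcal C}\le X$. Since $(1+z)e^{-z}$ has no linear term, the coefficients of the first product converge absolutely for $s>5$. In the sum over $A_0$, the inner product has at most $g$ factors and so has bounded coefficients. Corollary~\ref{residual} then proves the claim. The constant coefficient of $G$ is $1$.

Write $\sum_{R\in\cR}[R]=\sum_mZ_m(s)t^m$. By Proposition~\ref{restrictions}, the counting function of $Z_m$ is $\kappa_{K,m}X^{10}+O(X^{10-\eta})$. By Dirichlet's hyperbola method, the counting function of a product $Z_{m_1}\cdots Z_{m_k}$ is $X^{10}$ times a polynomial in $\log X$, up to a power-saving error. This polynomial has degree $k-1$ and leading coefficient
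\[ \frac{10^{k-1}\kappa_{K,m_1}\cdots\kappa_{K,m_k}}{(k-1)!}. \]
Multiplying by a series that converges absolutely at some $s<10$ preserves this shape and does not raise the degree.

The coefficient of $t^g$ in $\sum_A[A]$ is a finite sum of such products. The only one with $g$ factors $Z_m$ is $Z_1^g/g!$, and $\kappa_{K,1}=\kappa_K$. This proves the formula for $N_g(X)$. Finally, if $A$ is not a product of elliptic curves, then $k\le g-1$ in \eqref{decomp}. The same convolution shows that there are $O(X^{10}(\log X)^{g-2})$ such $A$, which completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{ADK} D. Abramovich, J. Denef and K. Karu. Weak toroidalization over non-closed fields. {\em Manuscripta Math.} 142 (2013).

\bibitem{BW} F. Barroero and M. Widmer. Counting lattice points and o-minimal structures. {\em Int. Math. Res. Not.} (2014).

\bibitem{GVF} I. Ben Yaacov, P. Destic, E. Hrushovski and M. Szachniewicz. Globally valued fields: foundations. Preprint, 2024.

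\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan. Existence of minimal models for varieties of log general type. {\em J. Amer. Math. Soc.} 23 (2010).

\bibitem{CP} F. Campana and M. P\u aun. Foliations with positive slopes and birational stability of orbifold cotangent bundles. {\em Publ. Math. IH\'ES} 129 (2019).

\bibitem{CHM} L. Caporaso, J. Harris and B. Mazur. Uniformity of rational points. {\em J. Amer. Math. Soc.} 10 (1997).

\bibitem{CK} S. Chan and P. Koymans. Counting elliptic curves by discriminant. arXiv:2611.31390.

\bibitem{DY} R. Darda and T. Yasuda. The Batyrev--Manin conjecture for DM stacks. {\em J. Eur. Math. Soc.}, online (2024).

\bibitem{dJS} R. de Jong and F. Shokrieh. Faltings height and N\'eron--Tate height of a theta divisor. {\em Compos. Math.} 158 (2022).

\bibitem{Edi} B. Edixhoven. N\'eron models and tame ramification. {\em Compos. Math.} 81 (1992).

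\bibitem{ESZB} J. Ellenberg, M. Satriano and D. Zureick-Brown. Heights on stacks and a generalized Batyrev--Manin--Malle conjecture. {\em Forum Math. Sigma} 11 (2023).

\bibitem{Fal} G. Faltings. Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern. {\em Invent. Math.} 73 (1983).

\bibitem{FC} G. Faltings and C.-L. Chai. {\em Degeneration of abelian varieties}. Springer, 1990.

\bibitem{Fle} H. Flenner. Restrictions of semistable bundles on projective varieties. {\em Comment. Math. Helv.} 59 (1984).

\bibitem{GGK} Z. Gao, T. Ge and L. K\"uhne. The uniform Mordell--Lang conjecture. arXiv:2105.15085.

\bibitem{GR} \'E. Gaudron and G. R\'emond. Polarisations et isog\'enies. {\em Duke Math. J.} 163 (2014).

\bibitem{HP} C. Han and J.-Y. Park. Enumerating odd-degree hyperelliptic curves and abelian surfaces over $\PP^1$. arXiv:2002.00563.

\bibitem{Hor} R. Hortsch. Counting elliptic curves of bounded Faltings height. arXiv:1505.05112.

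\bibitem{JOP} K. Jeong, G. Oh and J. Park. Counting elliptic curves over $\Q$ by conductor. arXiv:2612.24983.

\bibitem{LOT} R. Lemke Oliver and F. Thorne. Upper bounds on number fields of given degree and bounded discriminant. {\em Duke Math. J.} 171 (2022).

\bibitem{MW} D. Masser and G. W\"ustholz. Factorization estimates for abelian varieties. {\em Publ. Math. IH\'ES} 81 (1995).

\bibitem{OAI} OpenAI. Announced proof of Vojta's truncated height inequality, 2026. Cited here through \cite[Theorem 2.2]{JOP}.

\bibitem{Pas} H. Pasten. Arithmetic derivatives through geometry of numbers. {\em Canad. Math. Bull.} 65 (2022).

\bibitem{Sil} J. Silverman. Heights and elliptic curves. In {\em Arithmetic geometry}. Springer, 1986.

\bibitem{Sim} C. Simpson. Harmonic bundles on noncompact curves. {\em J. Amer. Math. Soc.} 3 (1990).

\bibitem{Voj98} P. Vojta. A more general $abc$ conjecture. {\em Int. Math. Res. Not.} (1998).

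\bibitem{Voj00} P. Vojta. On the $abc$ conjecture and Diophantine approximation by rational points. {\em Amer. J. Math.} 122 (2000).

\bibitem{Zar} Yu. Zarhin. A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction. {\em Invent. Math.} 79 (1985).

\bibitem{Zha} S. Zhang. Small points and adelic metrics. {\em J. Algebraic Geom.} 4 (1995).

\bibitem{Zuo} K. Zuo. On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications. {\em Asian J. Math.} 4 (2000).

\bibitem{Bou} {\em Bourgain's conjecture for the two-torus via Vojta's height inequality}. arXiv:2612.21341.

\bibitem{Man} {\em Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}. arXiv:2612.37749.

\end{thebibliography}

\end{document}
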